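\documentclass[11pt]{article}
\usepackage[total={7in, 8in}]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}

\title{Sharp dependence on the dimension for maximal averages and Hilbert transforms along orbits of anisotropic dilation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the $L^p$ norms of the maximal function and the Hilbert transform along the moment curve $(t,t^2,\dots,t^d)$ grow with $d$. For every $1<p<\infty$, the first is comparable to $(\log d)^{1/p}$ and the second to $\log d$. The upper bounds hold for all monomial curves in $\R^d$, whatever their exponents. For the maximal function this improves the $L^2$ bound $O(\log d)$ of Parissis to the sharp order, and shows that no dimension-free bound exists. The proof combines a Van der Corput estimate along the orbits of a dilation group with an entropy inequality which carries the estimate from $L^2$ to $L^p$ at no cost in the dimension. Generalized polar coordinates then give logarithmic bounds for polynomial Radon transforms with rough anisotropic kernels.
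\end{abstract}

\section{Introduction}

Averages and singular integrals along curves are basic objects of harmonic analysis \cite{SW78,St93}. To a curve $\gamma:\R\to\R^d$ one associates the operators
\begin{equation}\label{eq:ops}
Mf(x)=\sup_{r>0}\frac{1}{2r}\int_{-r}^r|f(x-\gamma(t))|\,dt
\qquad\mbox{and}\qquad
H_{\epsilon,R}f(x)=\int_{\epsilon<|t|<R}f(x-\gamma(t))\,\frac{dt}{t}.
\end{equation}
The model is the moment curve $\gamma(t)=(t,t^2,\dots,t^d)$. For this curve, both operators are bounded on $L^p(\R^d)$ for $1<p<\infty$, uniformly in $\epsilon$ and $R$ \cite{NRW,SW78}. Their norms are the best constants that work for all polynomial curves of degree $d$ in all Euclidean spaces. In this article we find the order of growth of these constants in $d$, for every $p$.

The moment curve is an orbit of the group of dilations $r^E=\exp((\log r)E)$ with $E=\diag(1,2,\dots,d)$. We work with the following larger class of orbits.

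\begin{definition}\label{def:curve}
Let $E=\diag(a_1,\dots,a_d)$, where the real numbers $a_j$ satisfy $a_1\geq1$ and $a_{j+1}\geq a_j+1$, and let $J$ be a diagonal matrix with entries $\pm1$. The curve given for $t>0$ by
\[
\gamma(t)=t^E(1,\dots,1)=(t^{a_1},\dots,t^{a_d}),\qquad \gamma(-t)=J\gamma(t),
\]
is called a \textbf{monomial curve} in $\R^d$.
\end{definition}

Note that $a_j\geq j$. Our main theorem reads as follows.

\begin{theorem}\label{thm:main}
For each $1<p<\infty$ there is a constant $C_p$, depending on $p$ alone, such that
\begin{equation}\label{eq:main}
\|M\|_{L^p\to L^p}\leq C_p(\log 2d)^{1/p}
\qquad\mbox{and}\qquad
\sup_{0<\epsilon<R}\|H_{\epsilon,R}\|_{L^p\to L^p}\leq C_p\log 2d
\end{equation}
for every $d\geq1$ and every monomial curve in $\R^d$. For the moment curve, both inequalities can be reversed with an absolute positive constant in place of $C_p$.
\end{theorem}

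We shall use the following standard transference principle (see \cite[Ch.~XI, \S2.4]{St93}). If $A:\R^d\to\R^m$ is linear and $v\in\R^m$, then the operators \eqref{eq:ops} for the curve $v+A\gamma$ have norms on $L^p(\R^m)$ no larger than those for $\gamma$ on $L^p(\R^d)$. This gives the next statement at once.

\begin{corollary}\label{cor:poly}
The bounds \eqref{eq:main} hold for every curve $v_0+t^{a_1}v_1+\dots+t^{a_d}v_d$ in $\R^m$, where the $a_j$ are distinct positive integers. They are uniform in $m$, in the exponents $a_j$ and in the vectors $v_j$.
\end{corollary}

\begin{example}
Take $m=1$ and $p=2$ in the corollary. The bound for $H_{\epsilon,R}$ then says that
\begin{equation}\label{eq:few}
\left|\int_{\epsilon<|t|<R}e^{iQ(t)}\,\frac{dt}{t}\right|\leq C\log 2d
\end{equation}
for each real polynomial $Q$ with at most $d$ non-constant terms, of any degree.
\end{example}

Let us compare these statements with earlier work. Stein and Wainger \cite{SW70} bounded the integral in \eqref{eq:few} in terms of the degree of $Q$. Parissis \cite{Pa08} proved that, among polynomials of degree $d$, the supremum of the principal value is comparable to $\log d$, as Carbery, Wainger and Wright had conjectured. This is the case $p=2$ of Theorem \ref{thm:main} for the Hilbert transform along the moment curve. Papadimitrakis and Parissis \cite{PP} extended that result to several variables. Guo \cite{Guo} showed that \eqref{eq:few} holds with some constant depending only on the number of terms.

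The closest result on the maximal function is also due to Parissis \cite{Pa10}, who proved $\|M\|_{L^2\to L^2}\leq C\log d$ for the moment curve. By interpolation this gives $(\log d)^{2/p}$ for $p\geq2$, and it leaves open both the true order of growth and the possibility of a dimension-free bound. Theorem \ref{thm:main} halves this exponent and shows that the new one is optimal. We know of no earlier logarithmic bound for $M$ when $p<2$, or for $H_{\epsilon,R}$ when $p\neq2$. We make no claim at $p=1$, and we do not claim that \eqref{eq:main} is sharp for each individual $E$.

Our starting point is an idea of Bui and Randles \cite{BR}. They treat an oscillatory integral that scales under a group $r^E$ by applying the Van der Corput lemma along the orbits of the group, and they ask nothing of the transverse directions. The feature we exploit is that such an estimate need not see the dimension. Following \cite{Pa08,Pa10}, we group the coordinates into about $\log d$ dyadic bands. Each band then satisfies an orbit estimate with absolute constants. As in Bourgain's work on convex bodies \cite{Bo} and in \cite{Pa10}, we compare the averages with smooth ones, which here are the $r^E$-dilates of a Gaussian.

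The main difficulty is to add up the bands in $L^p$. The triangle inequality gives at best $\log d$ for $M$, and the usual bootstrapping for $p<2$ loses further powers. We measure instead the amount by which Gaussian smoothing lowers $\|u\|_p^p$. This quantity is exactly additive over the bands, and we show that its contribution from each band is controlled by the $L^2$ orbit estimate. Its convexity properties are familiar from the theory of $\Phi$-entropies \cite{LO,Ch}. Our Lemma \ref{lem:weight} is in the spirit of the strong data processing inequalities of information theory \cite{Ra}.

The article is organized as follows. Section \ref{sec:orbit} proves the orbit estimate. Section \ref{sec:app} applies Theorem \ref{thm:main} and the polar-coordinate formula of \cite{BR} to Radon transforms in several variables. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. The appendix collects the facts about Gaussian smoothing that come from martingale theory.

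\section{Oscillation along orbits}\label{sec:orbit}

In this section $C$ denotes an absolute constant, and the exponents $a_j$ are as in Definition \ref{def:curve}. We use Descartes' rule for real exponential sums \cite[Ch.~3]{BE}. It states that a non-zero sum with $N$ terms has at most $N-1$ real zeros, counted with multiplicity. If it has exactly $N-1$, then its coefficients are non-zero and alternate in sign.

The first lemma says that consecutive exponents are the worst case for recovering a coefficient. Comparison arguments of this type are common in the theory of M\"untz polynomials \cite{BE}.

\begin{lemma}\label{lem:coef}
Let $q(s)=\sum_{i=1}^N\beta_ie^{a_is}$ have real coefficients, and suppose that $|q|\leq\alpha$ on a subset of $[-2,-1]$ of measure $\delta>0$. Then, for each $j$,
\[
|\beta_j|\leq\alpha\, e^{2a_j}(4e^3/\delta)^{N-1}.
\]
\end{lemma}

\begin{proof}
Choose $s_1<\dots<s_N$ in $[-2,-1]$ with $|q(s_i)|\leq\alpha$ and $s_{i+1}-s_i\geq\delta/N$. Put $t_i=e^{s_i}$ and $a=a_j$. For a set $Z$ of $N-1$ real numbers with $a\notin Z$, there is a unique sum $\varphi_Z(b)=\sum_iw_i(Z)t_i^b$ which vanishes on $Z$ and equals $1$ at $a$. For $Z_0=\{a_i:i\neq j\}$ we have $\beta_j=\sum_iw_i(Z_0)q(s_i)$. It therefore suffices to bound $\sum_i|w_i(Z_0)|$.

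Suppose that $Z'$ is obtained from $Z$ by moving one point $z$ towards $a$, without meeting $a$ or another point of $Z$. We claim that $|w_i(Z')|\geq|w_i(Z)|$ for all $i$. Assume $z>a$; the other case is the same with $-\infty$ in place of $+\infty$. The difference $\psi=\varphi_{Z'}-\varphi_Z$ vanishes at $a$ and on $Z\setminus\{z\}$, and $\psi(z)=\varphi_{Z'}(z)\neq0$. Thus each of $\varphi_Z$, $\varphi_{Z'}$, $\psi$ has exactly $N-1$ zeros, all simple, and has alternating coefficients. The functions $\psi$ and $\varphi_{Z'}$ agree at $z$ and have the same zeros to the right of $z$. The functions $\varphi_Z$ and $\varphi_{Z'}$ agree at $a$ and have equally many zeros to the right of $a$. So all three have the same sign near $+\infty$, and their coefficients have the same signs. Hence $w_i(Z')-w_i(Z)$ has the sign of $w_i(Z)$, which proves the claim.

Since the gaps between the $a_i$ are at least $1$, we may move the points of $Z_0$, nearest first, to the set $Z_1=\{a-j+1,\dots,a+N-j\}\setminus\{a\}$. The number $w_i(Z_1)t_i^{a-j+1}$ is the coefficient of $t^{j-1}$ in the Lagrange polynomial $\prod_{m\neq i}(t-t_m)/(t_i-t_m)$. We have $e^{-2}\leq t_i\leq1$ and $|t_i-t_m|\geq e^{-2}\delta|i-m|/N$. Therefore
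\[
\sum_i|w_i(Z_1)|\leq e^{2a}\Big(\frac{2e^2N}{\delta}\Big)^{N-1}\sum_{i=1}^N\frac{1}{(i-1)!\,(N-i)!}
=e^{2a}\Big(\frac{4e^2}{\delta}\Big)^{N-1}\frac{N^{N-1}}{(N-1)!},
\]
and the last fraction is at most $e^{N-1}$.
\end{proof}

\begin{lemma}\label{lem:vdc}
Let $Q(s)=\sum_{i=1}^N\xi_ie^{a_is}$ have real coefficients. If $j\leq N\leq2a_j$, then every interval $I\subseteq[-2,-1]$ satisfies
\[
\Big|\int_Ie^{iQ(s)}\,ds\Big|\leq C|\xi_j|^{-1/(4a_j)}.
\]
\end{lemma}

\begin{proof}
We may assume $|\xi_j|\geq1$. Put $\alpha=a_j|\xi_j|^{1/2}$, and let $\delta$ be the measure of $\{s\in I:|Q'(s)|\leq\alpha\}$. If $\delta>0$, Lemma \ref{lem:coef} applied to $Q'$ gives $|\xi_j|^{1/2}\leq(4e^4/\delta)^{2a_j}$. So $\delta\leq4e^4|\xi_j|^{-1/(4a_j)}$. By Descartes' rule, the rest of $I$ consists of at most $3N$ intervals on which $Q'$ is monotone and $|Q'|\geq\alpha$. By the Van der Corput lemma, these contribute at most $CN/\alpha\leq2C|\xi_j|^{-1/2}$ in total.
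\end{proof}

We now fix notation for the rest of the article. For $l\in\Z$, define
\[
T_l^\pm f(x)=\int_{l-2}^{l-1}f(x-\gamma(\pm e^s))\,ds.
\]
For $c\in[0,\infty)^d$, let $G_c$ be convolution with the centered Gaussian measure of covariance $\diag(c)$. Its multiplier is $\exp(-\frac12\sum_jc_j\xi_j^2)$, and $G_cG_{c'}=G_{c+c'}$. Inequalities between such vectors are meant coordinatewise.

Let $L=\lfloor\log_2d\rfloor+1$, and divide the coordinates into the bands
\[
B_\nu=\{j\leq d:2^{\nu-1}\leq j<2^\nu\},\qquad 1\leq\nu\leq L.
\]
For $t\in\R$, let $c^\nu(t)$ be the vector whose $j$th coordinate is $e^{2a_jt}$ if $j\in B_\nu$ and $0$ otherwise. Set
\[
b^\nu(t)=\sum_{\nu<\nu'\leq L}c^{\nu'}(t)\quad(0\leq\nu\leq L),\qquad
|\xi|_{\nu,t}=\Big(\sum_{j\in B_\nu}e^{2a_jt}\xi_j^2\Big)^{1/2}.
\]
Thus $b^L=0$, $b^{\nu-1}=b^\nu+c^\nu$, and $G_{b^0(t)}$ is convolution with the image of the standard Gaussian under $e^{tE}$.

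\begin{proposition}\label{prop:orbit}
Let $1\leq\nu\leq L$, let $t\leq l$ be integers, and let $\widehat S$ be the multiplier of $S=T_l^\pm G_{b^\nu(l)}$. Then
\[
|\widehat S(\xi)|\min\{1,|\xi|_{\nu,t}\}\leq Ce^{-(l-t)/4}\qquad\mbox{for all }\xi\in\R^d.
\]
\end{proposition}

\begin{proof}
After replacing $\xi$ by $e^{lE}\xi$ or $e^{lE}J\xi$, we may assume that $l=0$ and that the sign is $+$. Let $N=\max B_\nu$ and $\xi''=(\xi_j)_{j>N}$. Write $\xi\cdot\gamma(e^s)=Q(s)+Q_1(s)$, where $Q$ collects the terms with $j\leq N$. The variation of $Q_1$ on $[-2,-1]$ is at most $\sum_{j>N}|\xi_j|e^{-a_j}\leq|\xi''|$. Integration by parts gives
\[
|\widehat S(\xi)|\leq(1+|\xi''|)e^{-|\xi''|^2/2}\sup_I\Big|\int_Ie^{iQ}\Big|\leq2\sup_I\Big|\int_Ie^{iQ}\Big|,
\]
where $I$ runs over the subintervals of $[-2,-1]$.

Let $y=|\xi|_{\nu,t}$, which we may assume positive. Every $j\in B_\nu$ satisfies $\#B_\nu\leq a_j$ and $N\leq2a_j$. So some $j\in B_\nu$ has $|\xi_j|\geq ya_j^{-1/2}e^{-a_jt}$, and Lemma \ref{lem:vdc} yields $|\widehat S(\xi)|\leq Cy^{-1/(4a_j)}e^{t/4}$. Finally, $\min\{1,y\}\,y^{-1/(4a_j)}\leq1$.
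\end{proof}

\section{An application: Radon transforms with rough kernels}\label{sec:app}

Let $F=\diag(w_1,\dots,w_n)$ have positive integer entries, and put $\mu=\tr F$. Let $P:\R^n\to[0,\infty)$ be continuous, vanish only at $0$, and satisfy $P(r^Fy)=rP(y)$ for all $r>0$. No smoothness or convexity is assumed. By the main theorem of \cite{BR}, there is a finite Radon measure $\sigma_P$ on $\{P=1\}$ such that
\begin{equation}\label{eq:polar}
\int_{\R^n}h(y)\,dy=\int_{\{P=1\}}\int_0^\infty h(r^F\eta)\,r^{\mu-1}\,dr\,\sigma_P(d\eta)
\end{equation}
for every non-negative or integrable $h$. This measure is invariant under every linear map which preserves $P$.

Let $Q:\R^n\to\R^m$ be a polynomial map, and write
\[
Q(r^Fy)=Q(0)+\sum_{j=1}^dr^{a_j}Q_j(y)
\]
with distinct positive integers $a_j$. If $F$ is the identity, one may take $d=\deg Q$.

\begin{theorem}\label{thm:radon}
Let $1<p<\infty$. The following hold on $L^p(\R^m)$, with $C_p$ depending only on $p$.
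\begin{enumerate}
\item The operator
\[
f\mapsto\sup_{r>0}\frac{1}{|\{P<r\}|}\int_{\{P<r\}}|f(x-Q(y))|\,dy
\]
has norm at most $C_p\,\mu\,(\log2d)^{1/p}$.
\item Let $O=\diag((-1)^{w_1},\dots,(-1)^{w_n})$ and suppose that $P\circ O=P$. Let $K$ be a Borel function with $K(r^Fy)=r^{-\mu}K(y)$ and $K(Oy)=-K(y)$. Then, for all $0<\epsilon<R$, the operator
\[
f\mapsto\int_{\epsilon<P(y)<R}f(x-Q(y))K(y)\,dy
\]
has norm at most $C_p\|K\|_{L^1(\sigma_P)}\log2d$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $P(\eta)=1$, let $\gamma_\eta(t)=Q(0)+\sum_jt^{a_j}Q_j(\eta)$, and let $M^\eta$ and $H^\eta_{\epsilon,R}$ be the operators \eqref{eq:ops} for this curve. For $t>0$ we have $Q(t^F\eta)=\gamma_\eta(t)$ and $Q(t^FO\eta)=\gamma_\eta(-t)$.

By \eqref{eq:polar}, the average in the first statement is the $\sigma_P$-mean of
\[
\mu r^{-\mu}\int_0^r|f(x-\gamma_\eta(t))|\,t^{\mu-1}\,dt\leq2\mu M^\eta f(x).
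\]
By \eqref{eq:polar} and the invariance of $\sigma_P$ under $O$, the second operator equals $\frac12\int K(\eta)H^\eta_{\epsilon,R}\,\sigma_P(d\eta)$. Both statements now follow from Minkowski's inequality and Corollary \ref{cor:poly}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Until Subsection \ref{sub:lower}, we fix $1<p\leq2$. We write $A\lesssim B$ when $A\leq C_pB$, and $A\approx B$ when also $B\lesssim A$.

We take $f=G_c\varphi$, where all coordinates of $c$ are positive and $\varphi\geq0$ is continuous, compactly supported and not identically zero. Such functions are dense among the non-negative elements of $L^p$. The functions to which we apply the results of the next subsection are convolutions of $f$ with Gaussians and compactly supported probability measures. They are therefore strictly positive Schwartz functions and averages of translates of a fixed Gaussian, which justifies the differentiations below.

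\subsection{The entropy of Gaussian smoothing}

For $a,b\geq0$, homogeneity and Taylor's formula show that
\begin{equation}\label{eq:elem}
(a-2b)_+^p\lesssim(a^{p/2}-b^{p/2})^2\approx(a-b)^2(a+b)^{p-2}\approx a^p-b^p-pb^{p-1}(a-b).
\end{equation}
For non-negative $u,v\in L^p$, put
\[
\rho(u,v)=\|u^{p/2}-v^{p/2}\|_2\qquad\mbox{and}\qquad\Gamma_c(u)=\|u\|_p^p-\|G_cu\|_p^p.
\]
Then $\rho$ is a metric, and $\Gamma_c(u)$ is non-negative and increases with $c$.

The function $x^2y^{p-2}$ is convex on $\R\times(0,\infty)$. Indeed, its Hessian has a positive first entry and determinant $2(2-p)(p-1)x^2y^{2p-6}\geq0$. So \eqref{eq:elem} and Jensen's inequality give, for random non-negative functions $U$ and $V$,
\begin{equation}\label{eq:jensen}
\rho(\E U,\E V)^2\lesssim\E\,\rho(U,V)^2.
\end{equation}

A \textbf{path} is a locally absolutely continuous map $t\mapsto\kappa(t)\in[0,\infty)^d$ with non-decreasing coordinates. Along a path we use the weighted gradient $D=(\sqrt{\dot\kappa_j}\,\partial_j)_{j\leq d}$. The heat equation gives
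\begin{equation}\label{eq:fisher}
\frac{d}{dt}\|G_\kappa u\|_p^p=-\frac{p(p-1)}{2}\int|DG_\kappa u|^2(G_\kappa u)^{p-2}\,dx.
\end{equation}
Integrals in $t$ of expressions quadratic in $D$ do not depend on the parametrization of the path.

\begin{lemma}\label{lem:gap}
Let $Y$ be a centered Gaussian vector of covariance $\diag(c)$, and write $\tau_Yu=u(\cdot+Y)$.
\begin{enumerate}
\item[(a)] $\Gamma_c(u)\approx\E\,\rho(u,\tau_Yu)^2$, and $\rho(u,G_cu)^2\lesssim\Gamma_c(u)$.
\item[(b)] $\Gamma_c(u)\lesssim\rho(u,v)^2+\Gamma_c(v)$.
\item[(c)] $\Gamma_c(Su)\lesssim\Gamma_c(u)$ if $S$ is convolution with a probability measure.
\item[(d)] $\Gamma_{\eta c}(G_cu)\leq\eta\,\Gamma_c(u)$ for $\eta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V_c=\E\,\rho(u,\tau_Yu)^2$. Take $a=\tau_Yu$ and $b=G_cu$ in the last expression of \eqref{eq:elem}, and take the expectation and the integral. The linear term vanishes, and we get $\Gamma_c(u)\approx\E\,\rho(\tau_Yu,G_cu)^2$. Let $Y'$ be an independent copy of $Y$. By \eqref{eq:jensen} in one direction and the triangle inequality in the other, this is comparable to $\E\,\rho(\tau_Yu,\tau_{Y'}u)^2=V_{2c}$. Plancherel's theorem for $u^{p/2}$ gives $V_c\leq V_{2c}\leq2V_c$. This proves the first half of (a), and the second half follows from it and \eqref{eq:jensen}.

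Part (b) follows from (a) and the triangle inequality. Part (c) follows from (a) and \eqref{eq:jensen}.

For (d), consider $s\mapsto\|G_{sc}u\|_p^p$. By \eqref{eq:fisher} and the convexity of $x^2y^{p-2}$, the size of its derivative does not increase with $s$. So this function is convex, and its drop on $[1,1+\eta]$ is at most $\eta$ times its drop on $[0,1]$.
\end{proof}

The next lemma is the means by which an $L^2$ bound enters an $L^p$ estimate.

\begin{lemma}\label{lem:weight}
Let $\Lambda$ and $\Pi$ be linear operators between two $\sigma$-finite measure spaces, with $\Pi$ given by a positive kernel. Suppose that
\[
|\Lambda a|\leq\Pi|a|,\qquad\|\Pi\|_{L^1\to L^1}\leq2,\qquad\|\Lambda\|_{L^2\to L^2}\leq\varepsilon.
\]
Then, for every $w>0$ with $0<\Pi w<\infty$,
\[
\int|\Lambda a|^2(\Pi w)^{p-2}\leq2\varepsilon^{2(p-1)}\int|a|^2w^{p-2}.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $|\Lambda a|^2\leq\Pi(|a|^2/w)\,\Pi w$. So $\Lambda$ maps $L^2(w^{-1})$ to $L^2((\Pi w)^{-1})$ with norm at most $\sqrt2$. Interpolate between this bound and the unweighted one, with parameter $p-1$, by the Stein--Weiss theorem on change of measure \cite{SWe}.
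\end{proof}

We can now prove the central estimate. It says that each band spends a bounded amount of entropy over all scales $l$, and that it spends it near the scale of the average.

\begin{proposition}\label{prop:budget}
For $1\leq\nu\leq L$ and each integer $k\geq0$,
\begin{equation}\label{eq:band}
\sum_{l\in\Z}\Big(\|G_{b^\nu(l)+c^\nu(l-k-1)}T_l^\pm f\|_p^p-\|G_{b^\nu(l)+c^\nu(l-k)}T_l^\pm f\|_p^p\Big)\lesssim e^{-(p-1)k/4}\|f\|_p^p.
\end{equation}
Consequently,
\begin{equation}\label{eq:total}
\sum_{l\in\Z}\Gamma_{b^0(l)}(T_l^\pm f)\lesssim L\|f\|_p^p.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\nu$ and the sign. For $t\in\Z$ write
\[
P_t=G_{c^\nu(t)},\qquad c_t=c^\nu(t)-c^\nu(t-1),\qquad I_t=\Gamma_{c_t}(P_{t-1}f)=\|P_{t-1}f\|_p^p-\|P_tf\|_p^p.
\]
Then $\sum_tI_t\leq\|f\|_p^p$. Given $l$, let $S=T_l^\pm G_{b^\nu(l)}$ and $h=Sf$. We first show that
\begin{equation}\label{eq:step}
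\rho(P_{t-1}h,P_th)^2\lesssim e^{-(p-1)(l-t)/2}I_t\qquad(t\leq l).
\end{equation}

Let $Y$ be a centered Gaussian vector of covariance $\diag(c_t)$. We use Lemma \ref{lem:weight} for functions of $(x,Y)$, with the product of Lebesgue measure and the law of $Y$. Define
\[
\Lambda a=\tfrac12S\,\E\big[a(\cdot,Y)-a(\cdot-Y,Y)\big],\qquad
\Pi a=\tfrac12S\,\E\big[a(\cdot,Y)+a(\cdot-Y,Y)\big].
\]
Then $|\Lambda a|\leq\Pi|a|$, and $\Pi$ is a contraction on $L^1$. By Plancherel's theorem, the Cauchy--Schwarz inequality in $Y$, and Proposition \ref{prop:orbit},
\[
\|\Lambda\|_{L^2\to L^2}\leq\sup_\xi\tfrac12|\widehat S(\xi)|\big(\E|1-e^{-i\xi\cdot Y}|^2\big)^{1/2}
\leq\sup_\xi|\widehat S(\xi)|\min\{1,|\xi|_{\nu,t}\}\leq Ce^{-(l-t)/4}.
\]
Put $u=P_{t-1}f$, $a(x,Y)=u(x)-u(x+Y)$ and $w(x,Y)=u(x)+u(x+Y)$. Since $Y$ is symmetric,
\[
\Lambda a=P_{t-1}h-P_th\qquad\mbox{and}\qquad\Pi w=P_{t-1}h+P_th.
\]
By \eqref{eq:elem} and Lemma \ref{lem:gap}(a), we have $\E\int|a|^2w^{p-2}\approx\Gamma_{c_t}(u)=I_t$. So Lemma \ref{lem:weight} and \eqref{eq:elem} give \eqref{eq:step}.

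Now let $t=l-k$ and $m=l-\lfloor k/2\rfloor$. The $l$th term of \eqref{eq:band} is $\Gamma_{c_t}(P_{t-1}h)$. By Lemma \ref{lem:gap}(b) and (c),
\[
\Gamma_{c_t}(P_{t-1}h)\lesssim\rho(P_{t-1}h,P_mh)^2+\Gamma_{c_t}(P_mf).
\]
Since $c_t\leq e^{-2(m-t)}c_m\leq e^{-k}c_m$, Lemma \ref{lem:gap}(d) bounds the last term by $e^{-k}I_m$. By \eqref{eq:step} and the triangle inequality,
\[
\rho(P_{t-1}h,P_mh)\lesssim\sum_{i=\lfloor k/2\rfloor}^ke^{-(p-1)i/4}I_{l-i}^{1/2}.
\]
By Minkowski's inequality, the $\ell^2$ norm in $l$ of the right side is $\lesssim e^{-(p-1)k/8}\|f\|_p^{p/2}$. This proves \eqref{eq:band}.

Summing the $l$th term of \eqref{eq:band} over $k\geq0$ gives $\|G_{b^\nu(l)}T_l^\pm f\|_p^p-\|G_{b^{\nu-1}(l)}T_l^\pm f\|_p^p$. Summing this over $\nu$ gives $\Gamma_{b^0(l)}(T_l^\pm f)$. Hence \eqref{eq:total} follows.
\end{proof}

\subsection{The maximal function}

Put $\theta=(1+p)/2$ and
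\[
\Phi=\sup_{t\in\R}\big(G_{b^0(t)}(f^\theta)\big)^{1/\theta}.
\]
Lemma \ref{lem:app}(a), with exponent $p/\theta>1$, gives $\|\Phi\|_p\lesssim\|f\|_p$. For $t\geq l$ and $l-2\leq s\leq l-1$, the vector $v=\gamma(\pm e^s)$ satisfies
\begin{equation}\label{eq:shift}
\sum_j\frac{v_j^2}{b^0_j(t)}\leq e^{-2(t-l)}\sum_je^{-2a_j}\leq e^{-2(t-l)}.
\end{equation}
The translate by $v$ of the Gaussian of covariance $\diag(b^0(t))$ has a density with respect to that Gaussian. The $L^{\theta'}$ norm of this density is $\exp(\frac12(\theta'-1)\sum_jv_j^2/b_j^0(t))$, which is $\lesssim1$. H\"older's inequality therefore gives
\begin{equation}\label{eq:smooth}
G_{b^0(t)}T_l^\pm f\lesssim\Phi\qquad(t\geq l).
\end{equation}

\begin{proof}[Proof of the first inequality in \eqref{eq:main}]
Splitting $[-r,r]$ geometrically shows that $Mf\leq C\sup_l(T_l^+f+T_l^-f)$. By \eqref{eq:smooth},
\[
\sup_lT_l^\pm f\lesssim\Phi+\Big(\sum_l\big(T_l^\pm f-2G_{b^0(l)}T_l^\pm f\big)_+^p\Big)^{1/p}.
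\]
By \eqref{eq:elem}, Lemma \ref{lem:gap}(a) and \eqref{eq:total}, the integral of the sum over $l$ is $\lesssim L\|f\|_p^p$. Thus $\|Mf\|_p\lesssim L^{1/p}\|f\|_p$ for $1<p\leq2$, and this extends to all of $L^p$ by density. For exponents above $2$, interpolate between $L^2$ and $L^\infty$.
\end{proof}

\subsection{The Hilbert transform}

In this subsection $p<2$, $q=p/(p-1)$ and $T_l=T_l^+-T_l^-$.

\begin{proposition}\label{prop:bilinear}
For every real $g\in C_c^\infty(\R^d)$ with $|g|\leq1$,
\[
\sum_{l\in\Z}|\langle T_lf,g\rangle|\lesssim L\,\|f\|_p\,\|g\|_2^{2/q}.
\]
\end{proposition}

\begin{proof}
For each $l$ we form a path from $0$ to infinity. It runs first through the arcs
\[
\kappa=b^\nu(l)+c^\nu(t),\qquad-\infty<t\leq l,
\]
in the order $\nu=L,L-1,\dots,1$. It then follows $\kappa=b^0(t)$ for $t\geq l$. Along any path,
\[
\frac{d}{dt}\langle G_\kappa u,G_\kappa g\rangle=-\int DG_\kappa u\cdot DG_\kappa g\,dx.
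\]
For $k\geq0$, let $\mathcal T_{l,k}$ be the union of the $L$ pieces of these arcs on which $l-k-1\leq t\leq l-k$. Integrating the identity with $u=T_lf$ gives
\[
\sum_l|\langle T_lf,g\rangle|\leq\sum_{k\geq0}(X_k^++X_k^-)+X_\infty,
\]
where
\[
X_k^\pm=\sum_l\int_{\mathcal T_{l,k}}\!\int|DG_\kappa T_l^\pm f|\,|DG_\kappa g|\,dx\,dt,\qquad
X_\infty=\sum_l\int_l^\infty\!\!\int|DG_{b^0(t)}T_lf|\,|DG_{b^0(t)}g|\,dx\,dt.
\]

\emph{The terms $X_k^\pm$.} Fix $k$ and the sign. Put
\[
W_l=\sup_{\mathcal T_{l,k}}G_\kappa T_l^\pm f\qquad\mbox{and}\qquad Z_l=\int_{\mathcal T_{l,k}}|DG_\kappa g|^2\,dt.
\]
Apply the Cauchy--Schwarz inequality with the weight $(G_\kappa T_l^\pm f)^{p-2}$. By \eqref{eq:fisher} and \eqref{eq:band}, summed over $\nu$, we obtain
\begin{equation}\label{eq:Xk}
(X_k^\pm)^2\lesssim Le^{-(p-1)k/4}\|f\|_p^p\ \sum_l\int Z_lW_l^{2-p}\,dx.
\end{equation}
By Lemma \ref{lem:app}(b), \eqref{eq:smooth} and \eqref{eq:total}, there are functions $R_l\geq0$ with
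\[
W_l\lesssim\Phi+R_l\qquad\mbox{and}\qquad\sum_l\|R_l\|_p^p\lesssim L\|f\|_p^p.
\]

We need two bounds on the $Z_l$. For fixed $\nu$ and $k$, the pieces $b^\nu(l)+c^\nu(t)$, $l-k-1\leq t\leq l-k$, with $l\in\Z$, are disjoint parts of a single path. This is because $b^\nu(l)\leq b^\nu(l+1)$. Apply Lemma \ref{lem:app}(c) and (d) to each of these $L$ paths, and use the triangle inequality. This gives
\[
\Big\|\sum_lZ_l\Big\|_{q/2}\lesssim L\|g\|_2^{4/q}.
\]
Next, apply Lemma \ref{lem:app}(c) to the path belonging to each $l$. Then sum over $l$, using Lemma \ref{lem:app}(d) on each of the $L$ paths just described. This gives
\[
\sum_l\|Z_l\|_{q/2}^{q/2}\lesssim\sum_l\int_{\mathcal T_{l,k}}\|DG_{\kappa/2}g\|_2^2\,dt\leq2L\|g\|_2^2.
\]
Since $2/q+(2-p)/p=1$, H\"older's inequality yields
\begin{align*}
\sum_l\int Z_lW_l^{2-p}\,dx
&\lesssim\Big\|\sum_lZ_l\Big\|_{q/2}\|\Phi\|_p^{2-p}
+\Big(\sum_l\|Z_l\|_{q/2}^{q/2}\Big)^{2/q}\Big(\sum_l\|R_l\|_p^p\Big)^{(2-p)/p}\\
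&\lesssim L\|f\|_p^{2-p}\|g\|_2^{4/q}.
\end{align*}
By \eqref{eq:Xk}, we conclude that $X_k^\pm\lesssim Le^{-(p-1)k/8}\|f\|_p\|g\|_2^{2/q}$, which is summable in $k$.

\emph{The term $X_\infty$.} Here $\kappa=b^0(t)$ and $t\geq l$. Let $\Lambda=T_lG_{\kappa/2}$ and $\Pi=(T_l^++T_l^-)G_{\kappa/2}$. The multiplier of $T_l$ vanishes at $0$. By \eqref{eq:shift}, its modulus is at most $2e^{-(t-l)}(\sum_j\kappa_j\xi_j^2)^{1/2}$. Hence $\|\Lambda\|_{L^2\to L^2}\leq Ce^{-(t-l)}$.

Apply Lemma \ref{lem:weight} to each component of $DG_{\kappa/2}f$, with $w=G_{\kappa/2}f$. By \eqref{eq:smooth} we have $\Pi w\lesssim\Phi$, and so
\[
\int|DG_\kappa T_lf|^2\Phi^{p-2}\,dx\lesssim e^{-2(p-1)(t-l)}\mathcal I(t),\qquad
\mathcal I(t):=\int|DG_{\kappa/2}f|^2(G_{\kappa/2}f)^{p-2}\,dx.
\]
By \eqref{eq:fisher} for the path $\kappa/2$, we have $\int_\R\mathcal I(t)\,dt\lesssim\|f\|_p^p$. Use the Cauchy--Schwarz inequality in $x$, sum over $l\leq t$, and then use the Cauchy--Schwarz inequality in $t$. The result is
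\[
X_\infty^2\lesssim\|f\|_p^p\int\Phi^{2-p}\int_\R|DG_\kappa g|^2\,dt\,dx\lesssim\|f\|_p^2\|g\|_2^{4/q}.
\]
The last step uses H\"older's inequality and Lemma \ref{lem:app}(c) and (d).
\end{proof}

\begin{proof}[Proof of the second inequality in \eqref{eq:main}]
The operator $H_{\epsilon,R}$ differs from a finite sum of consecutive $T_l$ by convolution with a measure of mass at most $4$. Let $\mathcal H$ be such a sum. By density, Proposition \ref{prop:bilinear} extends to all real $f\in L^p$ and all real $g\in L^2$ with $|g|\leq1$. Taking $g$ to be the sign of $\mathcal Hf$ on a set $A$ of finite measure, and $0$ elsewhere, gives
\[
\int_A|\mathcal Hf|\lesssim L\|f\|_p|A|^{1/q}.
\]
So $\mathcal H$ is of weak type $(p,p)$ with constant $\lesssim L$, for each $1<p<2$. The Marcinkiewicz theorem gives the strong bound in the same range. Duality gives it for exponents above $2$, and interpolation gives it on $L^2$.
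\end{proof}

\subsection{The lower bounds}\label{sub:lower}

Let $\gamma$ be the moment curve and $1<p<\infty$. Since $\|M\|_{L^p\to L^p}\geq1$, we may assume $d\geq4$ when treating $M$. Consider the polynomial
\[
Q(t)=\sum_{j=1}^d\frac{(1-t)^j}{j}.
\]
For $1/d\leq t\leq1$, we have $0\leq\log(1/t)-Q(t)\leq1/(dt)\leq1$. Let $0\leq x\leq\log(d/2)$ and put $r=e^{-x}$. Then $|x-Q(t)|\leq1$ for all $t\in[r/2,r]$. So the maximal function of $\mathbf 1_{[-1,1]}$ along the curve $Q$ in $\R$ is at least $1/4$ on $[0,\log(d/2)]$. By transference,
\[
\|M\|_{L^p\to L^p}\geq\tfrac18\big(\log(d/2)\big)^{1/p}.
\]

The $L^p$ norm of a convolution operator is at least the supremum of its multiplier. Hence $\sup_{\epsilon,R}\|H_{\epsilon,R}\|_{L^p\to L^p}$ is at least the supremum of $|\mathrm{p.v.}\int_\R e^{iQ(t)}\,dt/t|$ over real polynomials $Q$ of degree at most $d$. By the theorem of Parissis \cite{Pa08}, this supremum is at least $c\log d$ with $c>0$ absolute. It is also at least $\pi$, as $Q(t)=t$ shows. This completes the proof of Theorem \ref{thm:main}. \qed

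\appendix
\section{Appendix}

We record the facts about Gaussian smoothing used above. The method is the classical passage to martingales due to Rota \cite{Ro} and Stein \cite{St70}. We include the proofs to show that the constants depend neither on the dimension nor on the path.

\begin{lemma}\label{lem:app}
Let $\kappa$ be a path, let $u\geq0$ be a Schwartz function, and let $g\in C_c^\infty(\R^d)$ be real with $|g|\leq1$.
\begin{enumerate}
\item[(a)] For $1<r<\infty$, $\|\sup_tG_{\kappa(t)}u\|_r\leq\frac{r}{r-1}\|u\|_r$. This holds for every continuous $u\in L^r$.
\item[(b)] If $1<p\leq2$ and $\kappa(t)\leq b$ for all $t$, then $\|(\sup_tG_{\kappa(t)}u-2G_bu)_+\|_p^p\leq C_p\Gamma_b(u)$.
\item[(c)] For $1\leq r<\infty$ and each measurable set $\mathcal T$ of parameters,
\[
\int\Big(\int_{\mathcal T}|DG_\kappa g|^2\,dt\Big)^r\,dx\leq C_r\int_{\mathcal T}\|DG_{\kappa/2}g\|_2^2\,dt.
\]
\item[(d)] $\int\|DG_{\kappa/2}g\|_2^2\,dt\leq2\|g\|_2^2$.
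\end{enumerate}
\end{lemma}

\begin{proof}
Part (d) follows from $\frac{d}{dt}\|G_{\kappa/2}g\|_2^2=-\frac12\|DG_{\kappa/2}g\|_2^2$.

For the other parts, monotone convergence lets us assume that the parameter interval is $[0,1]$. By adding segments, we may assume that $\kappa(0)=0$ and, in (b), that $\kappa(1)=b$. Let $\beta_1,\dots,\beta_d$ be independent Brownian motions. For $y\in\R^d$, put
\[
X_t=y+\Big(\beta_j\big(\tfrac12(\kappa_j(1)-\kappa_j(t))\big)\Big)_{j\leq d}.
\]
For each $y$, the process $N_t=G_{\kappa(t)/2}u(X_t)$ is a martingale as $t$ \emph{decreases} from $1$ to $0$. It starts at $N_1=G_{\kappa(1)/2}u(y)$ and ends at $N_0=u(X_0)$.

Write $\mathbf E$ for the expectation followed by integration in $y$. Under $\mathbf E$, each $X_t$ is distributed according to Lebesgue measure, and
\begin{equation}\label{eq:cond}
\mathbf E[\,h(X_t)\mid X_0=x\,]=G_{\kappa(t)/2}h(x).
\end{equation}
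In particular, $G_{\kappa(t)}u(x)=\mathbf E[N_t\mid X_0=x]$. Part (a) now follows from the inequalities of Jensen and Doob.

For (b), we have
\[
\big(\sup_tG_{\kappa(t)}u(x)-2G_bu(x)\big)_+\leq\mathbf E\big[\sup_t(N_t-2N_1)_+\bigm|X_0=x\big].
\]
The process $(N_t-2N_1)_+$ is a submartingale. By the inequalities of Jensen and Doob, and then \eqref{eq:elem}, the left side of (b) is at most
\[
C_p\,\mathbf E(N_0-2N_1)_+^p\leq C_p'\,\mathbf E(N_0^p-N_1^p)=C_p'\,\Gamma_{b/2}(u)\leq C_p'\,\Gamma_b(u).
\]

For (c), define $N_t$ with $g$ in place of $u$, and put
\[
A_t=\int_{\mathcal T\cap[0,t]}|DG_{\kappa(s)/2}g|^2(X_s)\,ds.
\]
Let $\mathcal F_t$ be generated by the $X_s$ with $s\geq t$. The quadratic variation of $N$ has density $\frac12|DG_{\kappa/2}g|^2(X_s)$, and $|N|\leq1$. Hence $\E[A_t\mid\mathcal F_t]\leq2$.

From $A_t^n=n\int_0^tA_s^{n-1}\,dA_s$ and induction, we get $\E[A_t^n\mid\mathcal F_t]\leq n!\,2^n$. The same identity then gives $\E A_1^n\leq n!\,2^{n-1}\E A_1$. Choosing an integer $n\geq r$ and using $A_1^r\leq A_1+A_1^n$, we obtain
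\[
\mathbf EA_1^r\leq C_r\,\mathbf EA_1=C_r\int_{\mathcal T}\|DG_{\kappa/2}g\|_2^2\,dt.
\]
Finally, $|DG_\kappa g|^2\leq G_{\kappa/2}(|DG_{\kappa/2}g|^2)$. So \eqref{eq:cond} shows that $\int_{\mathcal T}|DG_\kappa g|^2(x)\,dt\leq\mathbf E[A_1\mid X_0=x]$, and Jensen's inequality completes the proof.
\end{proof}

\end{document}
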